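\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\top}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cnt}{cnt}
\DeclareMathOperator{\poly}{poly}

\title{Deterministic construction of linear-size spectral sparsifiers\\ in almost logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of sparsifying a graph deterministically and in small space. Given an $n$-vertex graph with polynomially bounded integer weights, our algorithm outputs an $\eps$-spectral sparsifier with the optimal number $O(n/\eps^2)$ of edges, using space
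\[
\log n\cdot\big((\log\log n)/\eps\big)^{O(1)}.
\]
The earlier algorithm of Doron, Murtagh, Vadhan and Zuckerman enumerates a bounded-independence sample space. Even for constant $\eps$, it needs space about $\log^2 n$ to reach $O(n\log n)$ edges. We also obtain a deterministic $\mathsf{NC}$ algorithm for the Batson--Spielman--Srivastava theorem on arbitrary vectors, for $\eps$ at least inverse polylogarithmic. Both results adapt the framework of Servedio and Tan for turning approximate counting into search.
\end{abstract}

\section{Introduction}

Much of the progress on derandomizing small space has come from spectral graph theory. Undirected connectivity is in logarithmic space \cite{Rei08}, and Laplacian systems can be solved in space $O(\log n\log\log n)$ \cite{MRSV17}. Spectral sparsification \cite{SpT11}, the main tool behind fast Laplacian solvers, has been harder to carry out under the same constraints.

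\paragraph{The question we consider.}
For an edge $e=\{i,j\}$ let $b_e=\mathbf 1_i-\mathbf 1_j$, and for edge weights $y$ let $L_y=\sum_e y_eb_eb_e^\T$.
\begin{quote}
\emph{Input:} A simple $n$-vertex graph with weights $w$, and a parameter $\eps>0$.

\emph{Goal:} Output weights $y\ge0$, few of them nonzero, with $(1-\eps)L_w\preceq L_y\preceq(1+\eps)L_w$.
\end{quote}
Such a $y$ is an \emph{$\eps$-sparsifier}. There is always one with $O(n/\eps^2)$ edges \cite{BSS12}, and this is optimal \cite{CKST19}. Can a sparsifier of linear size, or even of nearly linear size, be found deterministically in nearly logarithmic space?

\subsection{Prior results and related work}

\paragraph{Sampling with bounded independence.}
Sampling edges independently by effective resistance gives $O(n\log n/\eps^2)$ edges \cite{SS11}. Doron, Murtagh, Vadhan and Zuckerman \cite{DMVZ20} showed that $k$-wise independent sampling gives $O(n^{1+2/k}\log n/\eps^2)$ edges. For polynomially bounded weights and constant $\eps$, trying all seeds takes space $O(k\log n+\log n\log\log n)$. Nearly linear size therefore costs nearly $\log^2n$ space, and linear size is out of reach. To our knowledge the question above has been open since their work.

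\paragraph{Linear-size sparsifiers.}
The deterministic algorithm of Batson, Spielman and Srivastava \cite{BSS12} adds one edge at a time. Lee and Sun \cite{LS17} add edges in random batches and need polylogarithmically many iterations. Reis and Rothvoss \cite{RR20} reduced sparsification to finding partial colorings. Their approach was made fast, with randomness, by Jambulapati, Reis and Tian \cite{JRT24}. It was made deterministic, with polynomially many steps, by Lau, Wang and Zhou \cite{LWZ25}.

\paragraph{Search from approximate counting.}
Servedio and Tan \cite{ST17} faced a similar situation when searching for a satisfying assignment of a dense CNF. The generator available to them had seed length about $\log^2n$, and fixing one bit at a time took too many stages. Their solution uses few stages. Each stage tries every seed of a much shorter generator, and an approximate counter chooses among the results.

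\subsection{Our main result and approach}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given $\eps\in(0,1/2]$ and an $n$-vertex graph with positive integer weights at most $\poly(n)$, outputs an $\eps$-sparsifier with $O(n/\eps^2)$ edges. It uses space $\log n\cdot((\log\log n)/\eps)^{O(1)}$.
\end{theorem}

The space is $\tilde O(\log n)$ whenever $\eps\ge(\log\log n)^{-O(1)}$. We do not know how to remove the polynomial dependence on $1/\eps$ while keeping the optimal size. For every $\eps$, the first phase of the algorithm already gives $n((\log n)/\eps)^{O(1)}$ edges in space $O(\log n(\log\log n)^2)$. The second phase applies to arbitrary vectors, and it yields a parallel algorithm.

\begin{theorem}\label{thm:nc}
Let $b_1,\dots,b_m\in\mathbb Q^n$ span $\R^n$, let $w_1,\dots,w_m>0$ be rational, and let $Z$ be their total bit length. Put $L_y=\sum_ey_eb_eb_e^\T$. For $\eps\in(0,1/2]$, uniform circuits of size $\poly(Z/\eps)$ and depth $((\log Z)/\eps)^{O(1)}$ compute $y\ge 0$ with $O(n/\eps^2)$ nonzero entries and $(1-\eps)L_w\preceq L_y\preceq(1+\eps)L_w$.
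\end{theorem}

\subsubsection{Warm up: why the number of stages matters}

Suppose an algorithm has $K$ stages, and each computes new weights from the old ones in space $S$. We cannot store the intermediate weights, so we recompute them on demand, and the total space is $O(KS)$. A stage that tries all $O(\log n)$-bit seeds and evaluates low-degree polynomials of matrices has $S=\tilde O(\log n)$. So we need $K=\poly(\log\log n)$.

Adding one edge at a time gives $K=\Omega(n)$. Potentials such as $\tr e^{A}$ allow much larger batches, but their usual analysis needs $K=\Omega(\log n)$ to control all $n$ eigenvalues. This brings us back to space $\log^2n$.

\subsubsection{Our approach: a hierarchy of eigenvalue counts}

As in \cite{ST17}, a stage has three ingredients.
\begin{enumerate}
\item A polynomial-size set of candidate updates, each acting on a large block of coordinates.
\item A lemma showing that some candidate is good.
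\item An approximate counter that finds a candidate which is almost as good. Ours counts the eigenvalues above a threshold.
\end{enumerate}

The first phase leaves $n\poly(\log n)$ edges for constant $\eps$. Its candidates come from a small-bias space, and its analysis uses the localization of electrical flows \cite{SRS18}. We claim no priority for this preliminary step.

The main work is in the second phase, which repeatedly deletes an eighth of the edges. It builds a partial coloring by a walk with $4$-wise independent increments. We keep $\log\log n$ thresholds and bound the number of eigenvalues above each of them. Suppose that only $k$ eigenvalues lie above one threshold. We pause the few coordinates that are strongly correlated with those $k$ directions. The increment, compressed to those directions, then has squared Frobenius norm proportional to $k^2/n$. Hence only about that many eigenvalues can cross the next threshold. The counts decrease doubly exponentially, and the last one is zero.

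The reduction to partial coloring is from \cite{RR20}. Moving barriers are from \cite{BSS12}, and the removal of heavy directions from a deterministic walk appears in \cite{LWZ25}. Walks with pairwise independent increments were used to derandomize matrix concentration in \cite{WLZ26}. The doubly exponential hierarchy is modeled on the layered induction for balanced allocations \cite{ABKU99}. What we add is its use for eigenvalues, which shortens the walk to $\poly(\log\log n)$ steps.

\subsection{Organization of this paper}

Section~\ref{sec:setup} normalizes the input and describes the counter. Section~\ref{sec:thin} gives the first phase. Section~\ref{sec:perturb} proves two perturbation bounds. We use them in Section~\ref{sec:exist} to show that a good step exists, and we find such a step in Section~\ref{sec:find}. Section~\ref{sec:done} proves the two theorems.

\section{Background and setup}\label{sec:setup}

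Logarithms are to base $2$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. For a symmetric matrix $A$, let $P_\theta(A)$ be the projection onto its eigenvectors with eigenvalue greater than $\theta$. Let $\cnt(A,\theta)$ be the rank of this projection. A condition involving $\pm A$ is required for both signs.

We use two standard sample spaces in $\{-1,1\}^N$. The first is $4$-wise independent, closed under negation, and has size $\poly(N)$ \cite{ABI86}. The second is $\delta$-biased and has size $\poly(N/\delta)$ \cite{NN93}. Using it in place of uniform bits changes the mean of a function by at most $\delta$ times the $\ell_1$ norm of its Fourier coefficients. Both can be listed in space logarithmic in their size.

\begin{theorem}[\cite{MRSV17}]\label{thm:solver}
Given a connected graph with positive integer weights $w$ bounded by $\poly(n)$, one can deterministically compute, in space $O(\log n\log\log n)$, a rational symmetric matrix $H$ with $\frac14L_w^+\preceq H\preceq\frac12L_w^+$.
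\end{theorem}

\paragraph{Some simplifying assumptions.}
We may treat connected components separately \cite{Rei08}, so assume the graph is connected. We may also assume $n\ge4$ and $\eps\ge n^{-1/2}$, since otherwise the input is already sparse enough. Put
\[
a_e=H^{1/2}b_e,\qquad M(y)=\sum_ey_ea_ea_e^\T=H^{1/2}L_yH^{1/2}.
\]
The Gram matrix $\Gamma_{ef}=b_e^\T Hb_f$ of these vectors is rational. On the image of $L_w$ we have $I/4\preceq M(w)\preceq I/2$.

Call $y\ge0$ \emph{close} if $\|M(y)-M(w)\|\le\eps/4$. A close $y$ is an $\eps$-sparsifier, and it satisfies $I/8\preceq M(y)\preceq I$ on that image. It therefore suffices to find a close $y$ with small support.

\begin{lemma}[Evaluating polynomials]\label{lem:eval}
Given $\Gamma$, a rational vector $y$ and a rational polynomial $s$ of degree $d$, of total bit length $Z\ge n+d$, the numbers $\tr s(M(y))$ and $a_e^\T s(M(y))a_e$ can be computed exactly in space $O(\log Z\log 2d)$. They can also be computed by uniform circuits of this depth and of size $\poly(Z)$.
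\end{lemma}
\begin{proof}
Let $Y=\mathrm{diag}(y)$. Then $\tr M(y)^k=\tr(\Gamma Y)^k$ for $k\ge1$, and $a_e^\T M(y)^ka_e=((\Gamma Y)^k\Gamma)_{ee}$ for $k\ge0$. Clear denominators and use repeated squaring. There are $O(\log 2d)$ levels, and all integers have $\poly(Z)$ bits. Iterated addition and multiplication are in uniform $\mathsf{TC}^0$ \cite{HAB02}.
\end{proof}

\begin{lemma}[Approximate eigenvalue counter]\label{lem:soft}
Let $[\theta,\theta+g]\subseteq[-1,1]$ with $g>0$, and let $0<\eta<1/2$. There is an explicit rational polynomial $s_\theta$ of degree $O(g^{-2}\log(1/\eta))$ such that every symmetric $A$ with $\|A\|\le1$ satisfies
\[
(1-\eta)P_{\theta+g}(A)\preceq s_\theta(A)\preceq P_\theta(A)+\eta I.
\]
\end{lemma}
\begin{proof}
Let $s_\theta(\lambda)$ be the probability that a $\mathrm{Binomial}(d,(1+\lambda)/2)$ variable exceeds $d(1+\theta+g/2)/2$, where $d\ge8g^{-2}\ln(1/\eta)$. On $[-1,1]$ it takes values in $[0,1]$. By Hoeffding's inequality it is at most $\eta$ for $\lambda\le\theta$ and at least $1-\eta$ for $\lambda\ge\theta+g$.
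\end{proof}

\section{Nearly linear size via the \cite{SRS18} localization theorem}\label{sec:thin}

The first phase uses two known results.

\begin{theorem}[Schild, Rao and Srivastava \cite{SRS18}]\label{thm:local}
For every connected $n$-vertex graph with positive weights $y$, the matrix with entries $\sqrt{y_ey_f}\,|b_e^\T L_y^+b_f|$ has operator norm $O(\log^2n)$.
\end{theorem}

\begin{theorem}[Matrix Bernstein inequality \cite{Tro12}]\label{thm:bern}
Let $X_e$ be independent symmetric $n\times n$ matrices with mean zero, $\|X_e\|\le\mu$ and $\|\sum_e\E X_e^2\|\le\nu$. Then $\Pr[\|\sum_eX_e\|\ge t]\le2n\exp(-t^2/(2\nu+2\mu t/3))$.
\end{theorem}

Let $\rho_0=(C_0(\log n)/\eps)^{32}$, where $C_0$ is a sufficiently large absolute constant.

\begin{lemma}[One stage of the first phase]\label{lem:thin}
Let $y$ be close, with $N=\rho n$ nonzero entries, where $\rho\ge\rho_0$. Given $y$ and $\Gamma$, we can find in space $O(\log n\log\log n)$ weights $y'\ge0$ with at most $\rho^{4/5}n$ nonzero entries and $\|M(y')-M(y)\|\le2\rho^{-1/32}$.
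\end{lemma}
\begin{proof}
Let $p=2^{-h}$ be the largest power of two that is at most $\rho^{-1/4}$. Call an edge in the support \emph{light} if $y_e|a_e|^2\le p^2$. Since $\tr M(y)\le n$, at most $n/p^2\le4\rho^{1/2}n$ edges of the support are not light. These keep their weights. Each light edge receives $h$ random signs, and we let $\xi_e\in\{0,1\}$ indicate that all of them are $1$. Its new weight is $y'_e=y_e\xi_e/p$.

For the analysis put $z_e=\sqrt{y_e}\,(L_y^+)^{1/2}b_e$ and
\[
X=\sum_{e\text{ light}}(\xi_e/p-1)z_ez_e^\T .
\]
We have $\sum_ez_ez_e^\T\preceq I$, so $\|X\|\le1/p$. Closeness gives $L_y^+\preceq8H$, so light edges have $|z_e|^2\le8p^2$. Closeness also gives $\|M(y')-M(y)\|\le\|X\|\,\|M(y)\|\le\|X\|$. Let $k$ be the least even integer with $p^{k/8}\le1/(12n)$. Since $\rho\le n$, we have $p^{-k}\le\poly(n)$.

First suppose that the signs are independent. Theorem~\ref{thm:bern}, with $\mu=\nu=8p$ and $t=p^{1/4}$, gives
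\[
\E\tr X^k\le n\Big(p^{k/4}+p^{-k}\cdot2n\exp(-p^{-1/2}/22)\Big)\le2np^{k/4}.
\]
The last step uses $p^{-1/2}\ge(C_0\log n)^4$.

Next expand $\tr X^k$ as a sum over $k$-tuples of light edges, with $e_{k+1}=e_1$:
\[
\tr X^k=\sum_{e_1,\dots,e_k}\ \prod_{j=1}^k(\xi_{e_j}/p-1)\,\langle z_{e_j},z_{e_{j+1}}\rangle .
\]
Each factor $\xi_e/p-1$ is a sum of $2^h-1$ characters. By Theorem~\ref{thm:local}, the Fourier $\ell_1$ norm of $\tr X^k$ is therefore at most $p^{-k}N\cdot O(\log^2n)^k\le Np^{-2k}$.

Now draw the signs from a $\delta$-biased space with $\delta=p^{3k}/N\ge1/\poly(n)$. Then $\E\tr X^k\le3np^{k/4}$ and $\E\xi_e\le2p$. By Markov's inequality, some seed has $\tr X^k\le12np^{k/4}\le p^{k/8}$ and selects at most $8pN$ light edges. For this seed $\|X\|\le p^{1/8}$, and the support of $y'$ has size at most $12\rho^{3/4}n\le\rho^{4/5}n$.

The algorithm takes the first seed for which the support has size at most $\rho^{4/5}n$ and
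\[
\tr M(y'-y)^{8\ell}\le np^{\ell},\qquad\text{where }\ell=\lceil\log n\rceil.
\]
The seed found above passes both tests. Any seed that passes has $\|M(y'-y)\|\le2p^{1/8}\le2\rho^{-1/32}$. The space bound follows from Lemma~\ref{lem:eval}.
\end{proof}

\section{Controlling eigenvalues under a small perturbation}\label{sec:perturb}

Our first bound will control most of the eigenvalues. For an integer $q\ge1$ let
\[
f(\lambda)=\sum_{j=0}^q\lambda^{2j},\qquad f_1(\lambda)=\sum_{j=0}^q(j+1)\lambda^{2j}.
\]

\begin{lemma}[Expansion of the potential]\label{lem:expand}
If $B$ and $E$ are symmetric and $4q\|E\|\le1$, then
\[
\tr f(B+E)\le\tr f(B)+\tr(f'(B)E)+8\tr\big(f_1(B)Ef(B)E\big)+32(q\|E\|)^3\tr f(B).
\]
\end{lemma}
\begin{proof}
From $|\lambda|^{2j+1}\le(\lambda^{2j}+\lambda^{2j+2})/2$ we get
\begin{equation}\label{eq:odd}
\sum_{a=0}^{2q}|\lambda|^a\le2f(\lambda),\qquad\sum_{a=0}^{2q-2}(a+1)|\lambda|^a\le4f_1(\lambda).
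\end{equation}
Group the terms of $\tr f(B+E)$ by their degree in $E$. Degrees zero and one give the first two terms of the bound.

In an eigenbasis of $B$, with eigenvalues $\lambda_i$, the terms of degree two sum to
\[
\sum_{j=1}^qj\sum_{a+b=2j-2}\tr(B^aEB^bE)
\le\sum_{i,l}E_{il}^2\sum_{a,b\le2q-2}\frac{(a+1)+(b+1)}2\,|\lambda_i|^a|\lambda_l|^b.
\]
By symmetry in $i$ and $l$ and by \eqref{eq:odd}, this is at most $8\sum_{i,l}E_{il}^2f_1(\lambda_i)f(\lambda_l)$, which is the third term.

For $s\ge3$, the expansion of $(B+E)^{2j}$ has at most $(2q)^s$ words of degree $s$ in $E$. By H\"older's inequality, each has trace at most $\|E\|^s\tr|B|^{2j-s}$. Summing over $j$ with \eqref{eq:odd}, and then over $s$, gives at most $2\tr f(B)\sum_{s\ge3}(2q\|E\|)^s\le32(q\|E\|)^3\tr f(B)$.
\end{proof}

Our second bound will control the few exceptional eigenvalues. It shows that only the compression of the perturbation to the top eigenspace matters, up to a small shift of the threshold.

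\begin{lemma}[Crossing a threshold]\label{lem:cross}
Let $A$ and $D$ be symmetric with $\|D\|\le\tau\le\gamma/4$. Let $P=P_{\theta-\gamma/2}(A)$. Let $R$ equal $(\theta I-A)^{-1}$ on the kernel of $P$ and zero on its image. Suppose that
\[
PDP+PDRDP\preceq X+\mu I
\]
for a symmetric $X$ and some $\mu\ge0$. Then for every $\beta>0$,
\[
\cnt\big(A+D,\ \theta+\mu+8\tau^3/\gamma^2+\beta\big)\le\cnt(A,\theta)+\|X\|_F^2/\beta^2.
\]
\end{lemma}
\begin{proof}
Let $Q=I-P$. On the image of $Q$, the matrix $Q(\theta I-A-D)Q$ is at least $(\gamma/4)I$. Let $R'$ be its inverse there, extended by zero. Then $R'-R=R'DR$ has norm at most $(4/\gamma)\tau(2/\gamma)=8\tau/\gamma^2$.

Write a vector as $u+u'$ with $u=Pu$ and $u'=Qu'$. Since $QAP=0$, maximizing over $u'$ gives
\[
(u+u')^\T(A+D-\theta I)(u+u')\le u^\T(A-\theta I+D+DR'D)u.
\]
Consequently
\[
A+D-(\theta+\mu+8\tau^3/\gamma^2+\beta)I\preceq P(A-\theta I)P+(X-\beta I).
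\]
The first summand on the right has $\cnt(A,\theta)$ positive eigenvalues. The second has at most $\|X\|_F^2/\beta^2$. The number of positive eigenvalues is subadditive and is monotone under $\preceq$.
\end{proof}

\section{Existence of a good step}\label{sec:exist}

In this section and the next, $v_1,\dots,v_N\in\R^n$ satisfy $\sum_iv_iv_i^\T\preceq I$, and $\sigma\le2^{-11}$ is a power of two with $\sigma^2\ge n/N$. Write $A(x)=\sum_ix_iv_iv_i^\T$, and note that $\|A(x)\|\le\|x\|_\infty$. We want $x\in[-1,1]^N$ with many entries equal to $\pm1$ and with $\|A(x)\|=O(\sigma)$.

\subsection{Setting of parameters}

Let $J=\lceil\log\log n\rceil$ and $\gamma=\sigma/J$. The step size $\tau$ is the largest power of two that is at most $c\gamma^4$, and we take $q=3\log(1/\tau)$ in the definition of $f$. For a small enough absolute constant $c$,
\begin{equation}\label{eq:tau}
1024q^3\tau\le\sigma^3\qquad\text{and}\qquad\tau\le2^{-28}\gamma^3.
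\end{equation}
Set $T=4/\tau^2$ and $\Delta=\tau^2\sigma/4$. For $0\le j\le J$ and $t\ge0$ define
\[
r_t=128\sigma(1+\tau^2/64)^t,\qquad\theta_{j,t}=1024\sigma+j\gamma+t\Delta,\qquad k_j=n\tau^52^{-2^j}.
\]
These satisfy $k_{j+1}=k_j^2/(n\tau^5)$ and $k_J<1$. Also $r_t\le256\sigma$ for $t\le T+1$. We use the polynomials $s_\theta$ of Lemma~\ref{lem:soft} with $g=\Delta/2$ and $\eta=k_J/(4nT)$. Their degree is $\log n\cdot\poly(1/\tau)$. Finally, let
\[
\Psi_t(x)=\frac{\tr f(A(x)/r_t)}n-\frac{|x|^2}N .
\]

\begin{definition}
A vector $x\in[-1,1]^N$ whose entries are multiples of $\tau$ is \emph{$t$-good} if
\begin{enumerate}
\item[(G1)] $\Psi_t(x)\le1-t\tau^2/4$, and
\item[(G2)] $\cnt(\pm A(x),\theta_{j,t})\le tk_j/T$ for all $1\le j\le J$.
\end{enumerate}
\end{definition}

The zero vector is $0$-good. Since $\Psi_t\ge0$ on $[-1,1]^N$, condition (G1) forces $t\le T$. It also gives $\tr f(A(x)/r_t)\le2n$.

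An eigenvalue of $A(x)$ with absolute value above $512\sigma$ contributes at least $4^q=\tau^{-6}$ to this trace. So there are at most $2n\tau^6\le k_0$ such eigenvalues. Every $t$-good $x$ therefore satisfies
\begin{equation}\label{eq:counts}
\cnt(\pm A(x),\theta_{j,t})\le k_j\quad(0\le j\le J),\qquad\|A(x)\|\le\theta_{J,T}=1026\sigma .
\end{equation}

\subsection{The candidates}

Fix a $t$-good $x$ with fewer than $N/4$ entries equal to $\pm1$. Put $A=A(x)$ and $B=A/r_{t+1}$. Since $r_{t+1}\ge r_t$, we have $\tr f(B)\le2n$. Call coordinate $i$ \emph{active} if $|x_i|<1$ and
\begin{align}
v_i^\T f(B)v_i&\le16n/N,\label{eq:a1}\\
v_i^\T s_{\theta_{j,t}}(\pm A)v_i&\le32Jk_j/N\qquad(0\le j<J).\label{eq:a2}
\end{align}

For positive semidefinite $S$ we have $\sum_iv_i^\T Sv_i\le\tr S$. Hence at most $N/8$ coordinates violate \eqref{eq:a1}. By \eqref{eq:counts}, $\tr s_{\theta_{j,t}}(\pm A)\le k_j+n\eta\le2k_j$. So each of the $2J$ conditions in \eqref{eq:a2} excludes at most $N/(16J)$ coordinates. It follows that at least $N/2$ coordinates are active.

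Each $\zeta$ in the $4$-wise independent sample space defines a \emph{candidate} $x+\delta$, where $\delta_i=\tau\zeta_i$ for active $i$ and $\delta_i=0$ otherwise. Every candidate lies in $[-1,1]^N$, and its entries are multiples of $\tau$.

\begin{lemma}[Existence of a good step]\label{lem:exist}
Some candidate $x'$ satisfies (G1) at time $t+1$ and
\[
\cnt\big(\pm A(x'),\theta_{j,t}+\Delta/2\big)\le(t+\tfrac12)k_j/T\qquad(1\le j\le J).
\]
\end{lemma}
\begin{proof}
Choose $\zeta$ at random. Put $D=A(\delta)$ and $E=D/r_{t+1}$, so that $\|D\|\le\tau$ and $\|E\|\le\tau/\sigma$. All sums over $i$ and $l$ below range over active coordinates. We define two events, each of probability at least $3/4$ and each invariant under $\zeta\mapsto-\zeta$.

\medskip\noindent\emph{The potential.}
The variable $U=\tr(f_1(B)Ef(B)E)$ is nonnegative. By \eqref{eq:a1} and $n/N\le\sigma^2$,
\[
\E U=\frac{\tau^2}{r_{t+1}^2}\sum_i\big(v_i^\T f_1(B)v_i\big)\big(v_i^\T f(B)v_i\big)\le\frac{\tau^2}{1024}\tr f_1(B).
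\]
The first event is that $8U\le(\tau^2/32)\tr f_1(B)$. It has probability at least $3/4$ by Markov's inequality.

Since $A/r_t=(1+\tau^2/64)B$,
\[
\tr f(A/r_t)\ge\tr f(B)+\frac{\tau^2}{32}\sum_{j=1}^qj\tr B^{2j}=\tr f(B)+\frac{\tau^2}{32}\big(\tr f_1(B)-\tr f(B)\big).
\]
On the first event we thus have $\tr f(B)+8U\le\tr f(A/r_t)+n\tau^2/16$. By \eqref{eq:tau}, Lemma~\ref{lem:expand} applies, and its last term is at most $64n(q\tau/\sigma)^3\le n\tau^2/16$. Moreover $|\delta|^2\ge\tau^2N/2$. Hence
\begin{equation}\label{eq:drop}
\Psi_{t+1}(x+\delta)\le\Psi_t(x)-\frac{3\tau^2}8+\left[\frac{\tr(f'(B)E)}n-\frac{2\langle x,\delta\rangle}N\right].
\end{equation}

\medskip\noindent\emph{The counts.}
Fix $0\le j<J$ and let $\theta=\theta_{j+1,t}$. We treat $(A,D)$; the argument for $(-A,-D)$ is the same because $f$ is even. Take $P$ and $R$ as in Lemma~\ref{lem:cross}.

We have $\theta-\gamma/2\ge\theta_{j,t}+\Delta/2$, so $P\preceq2s_{\theta_{j,t}}(A)$. By \eqref{eq:a2}, every active $i$ satisfies
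\[
|Pv_i|^2\le\alpha:=64Jk_j/N.
\]

Next we claim that $R\preceq f(B)/(512\sigma)$. Consider an eigenvalue $\lambda$ of $A$. If $\lambda\le512\sigma$, the corresponding eigenvalue of $R$ is at most $1/(512\sigma)$, while $f\ge1$. If $\lambda>512\sigma$, it is at most $2/\gamma$, while $f(\lambda/r_{t+1})\ge\tau^{-6}\ge1024J$. This proves the claim. By \eqref{eq:a1} it follows that $v_i^\T Rv_i\le\sigma/32$ for active $i$.

Now separate the diagonal terms of $PDRDP$ from the rest:
\[
PDRDP=\tau^2\sum_i(v_i^\T Rv_i)\,Pv_iv_i^\T P+W,\qquad W=\sum_{i\ne l}\delta_i\delta_l\,(v_i^\T Rv_l)\,Pv_iv_l^\T P.
\]
The diagonal part is at most $(\tau^2\sigma/32)I$. So Lemma~\ref{lem:cross} applies with $X=PDP+W$ and $\mu=\tau^2\sigma/32$. We have $\|X\|_F^2\le V$, where $V=2\|PDP\|_F^2+2\|W\|_F^2$ is an even function of $\zeta$. By $4$-wise independence,
\[
\E\|PDP\|_F^2\le\tau^2N\alpha^2,\qquad
\E\|W\|_F^2\le2\tau^4\alpha^2\sum_{i,l}(v_i^\T Rv_l)^2\le2\tau^4\alpha^2\tr R^2\le\frac{8\tau^4\alpha^2n}{\gamma^2}.
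\]
Since $n\le N$ and $\tau\le\gamma/4$, this gives $\E V\le3\tau^2N\alpha^2\le2^{14}\tau^2J^2k_j^2/n$.

The second event is that $V\le2^{17}\tau^2J^3k_j^2/n$ for all $2J$ choices of $j$ and sign. By Markov's inequality and a union bound, it has probability at least $3/4$.

Take $\beta=\tau^2\sigma/16$. By \eqref{eq:tau} we have $\mu+8\tau^3/\gamma^2+\beta\le\Delta/2$. On the second event, again by \eqref{eq:tau},
\[
\frac V{\beta^2}\le\frac{2^{25}J^3k_j^2}{n\tau^2\sigma^2}\le\frac{k_j^2}{8n\tau^3}=\frac{k_{j+1}}{2T}.
\]
Lemma~\ref{lem:cross} and (G2) now give the required bound at level $j+1$.

\medskip\noindent\emph{Choosing the sign.}
Some $\zeta$ lies in both events, and then so does $-\zeta$. The bracket in \eqref{eq:drop} is linear in $\delta$, so it is nonpositive for one of the two. That candidate satisfies (G1) at time $t+1$.
\end{proof}

\section{Finding a step that is almost as good}\label{sec:find}

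We do not compute the counts in Lemma~\ref{lem:exist} exactly. That lemma leaves slack in both the threshold and the count, and this slack absorbs the error of the counter.

\begin{corollary}[One stage of the second phase]\label{cor:stage}
Let $x$ be $t$-good with fewer than $N/4$ entries equal to $\pm1$. Accept a candidate $x'$ if it satisfies (G1) at time $t+1$ and
\[
\tr s_{\theta_{j,t}+\Delta/2}(\pm A(x'))\le(1-\eta)(t+1)k_j/T\qquad(1\le j\le J).
\]
Then some candidate is accepted, and every accepted candidate is $(t+1)$-good.
\end{corollary}
\begin{proof}
The trace is at least $(1-\eta)\cnt(\pm A(x'),\theta_{j,t+1})$ by Lemma~\ref{lem:soft}. Hence every accepted candidate satisfies (G2) at time $t+1$.

Now consider the candidate from Lemma~\ref{lem:exist}. It satisfies (G1), so $t+1\le T$. By Lemma~\ref{lem:soft}, its trace is at most $(t+\frac12)k_j/T+n\eta$. It is accepted because
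\[
n\eta+\eta(t+1)k_j/T\le2n\eta=k_J/(2T)\le k_j/(2T).\qedhere
\]
\end{proof}

\begin{corollary}[Deleting an eighth of the support]\label{cor:round}
Let $y\ge0$ have $N$ nonzero entries and $M(y)\preceq I$. Let $\sigma\le2^{-11}$ be a power of two with $\sigma^2\ge n/N$. In $O(((\log\log n)/\sigma)^8)$ stages we can find $y'\ge0$ with at most $7N/8$ nonzero entries and $\|M(y')-M(y)\|\le1026\sigma$. Each stage makes $\poly(N)$ calls to Lemma~\ref{lem:eval}, in two parallel batches, with degree $\log n\cdot\poly((\log\log n)/\sigma)$.
\end{corollary}
\begin{proof}
Take $v_e=\sqrt{y_e}\,a_e$ for $e$ in the support of $y$. Then $A(x)=M((x_ey_e)_e)$ and $v_e^\T Sv_e=y_e\,a_e^\T Sa_e$, so Lemma~\ref{lem:eval} evaluates all of our tests. The first batch finds the active coordinates and the second tests the candidates.

Start from $x=0$, and repeatedly move to the first accepted candidate. No vector is $(T+1)$-good. So within $T$ stages we reach a good $x$ with at least $N/4$ entries equal to $\pm1$. After replacing $x$ by $-x$ if necessary, at least $N/8$ entries equal $-1$. Set $y'_e=(1+x_e)y_e$. The error bound follows from \eqref{eq:counts}.
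\end{proof}

\section{Putting the pieces together}\label{sec:done}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $y=w$. We show that the errors of each phase sum to at most $\eps/8$. By induction, $y$ is then close throughout, as Lemma~\ref{lem:thin} and Corollary~\ref{cor:round} require.

\medskip\noindent\emph{First phase.}
Apply Lemma~\ref{lem:thin} while the support has size at least $\rho_0n$. Each application multiplies $\log\rho$ by at most $4/5$, so there are $O(\log\log n)$ stages. Their total error is $O(\log\log n)\cdot\rho_0^{-1/32}\le\eps/8$.

\medskip\noindent\emph{Second phase.}
Let $K=\lceil\log_{8/7}\rho_0\rceil=O(\log((\log n)/\eps))$, and let $C_1$ be a large absolute constant. While the support has size $N>C_1^2n/\eps^2$, apply Corollary~\ref{cor:round}, taking $\sigma$ to be the least power of two with
\[
\sigma\ge\max\Big\{\sqrt{n/N},\ \frac{\eps}{C_1K}\Big\}.
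\]
There are at most $K$ applications. The values $\sqrt{n/N}$ are below $\eps/C_1$ and grow by a factor of at least $\sqrt{8/7}$ each time, so they sum to at most $16\eps/C_1$. The total error is therefore at most $2052\cdot17\eps/C_1\le\eps/8$. For large $C_1$ we also have $\sigma\le2^{-11}$.

The final $y$ is close and has $O(n/\eps^2)$ nonzero entries.

\medskip\noindent\emph{Space.}
The two phases together have $((\log\log n)/\eps)^{O(1)}$ stages. A weight is only ever multiplied by zero, by $1/p$, or by a multiple of $\tau$ in $[0,2]$. Since $\eps\ge n^{-1/2}$, all weights and parameters have $\poly(n)$ bits.

By Lemma~\ref{lem:eval}, a stage uses space $O(\log n\cdot\log((\log n)/\eps))$, including its $O(\log n)$-bit seed. Entries of $\Gamma$ are recomputed on demand by Theorem~\ref{thm:solver}. Composing the stages adds their space bounds, for a total of $\log n\cdot((\log\log n)/\eps)^{O(1)}$.
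\end{proof}

Stopping after the first phase gives $n((\log n)/\eps)^{32}\cdot O(1)$ edges in space $O(\log n(\log\log n)^2)$, as stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Compute $H=(2L_w)^{-1}$ exactly in $\mathsf{NC}$ \cite{Csa76}, and define $a_e$, $\Gamma$ and $M$ as before. Then $M(w)=I/2$. If $n<4$, pad the vectors $a_e$ with zeros.

Sections~\ref{sec:perturb}--\ref{sec:find} do not use any property of graphs. So we skip the first phase and run the second with $K=\lceil\log_{8/7}(m+1)\rceil$. The error analysis is unchanged, and there are $((\log Z)/\eps)^{O(1)}$ stages. Each stage tests all of its candidates in parallel. By Lemma~\ref{lem:eval}, this takes size $\poly(Z/\eps)$ and depth $O(\log^2(Z/\eps))$.
\end{proof}

\begin{thebibliography}{DMVZ20}
\small
\bibitem[ABI86]{ABI86} N.~Alon, L.~Babai and A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 1986.
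\bibitem[ABKU99]{ABKU99} Y.~Azar, A.~Broder, A.~Karlin and E.~Upfal. Balanced allocations. \emph{SIAM J. Comput.}, 1999.
\bibitem[BSS12]{BSS12} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.
\bibitem[CKST19]{CKST19} C.~Carlson, A.~Kolla, N.~Srivastava and L.~Trevisan. Optimal lower bounds for sketching graph cuts. \emph{SODA}, 2019.
\bibitem[Csa76]{Csa76} L.~Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.}, 1976.
\bibitem[DMVZ20]{DMVZ20} D.~Doron, J.~Murtagh, S.~Vadhan and D.~Zuckerman. Spectral sparsification via bounded-independence sampling. \emph{ICALP}, 2020.
\bibitem[HAB02]{HAB02} W.~Hesse, E.~Allender and D.~Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[JRT24]{JRT24} A.~Jambulapati, V.~Reis and K.~Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{SODA}, 2024.
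\bibitem[LS17]{LS17} Y.~T.~Lee and H.~Sun. An SDP-based algorithm for linear-sized spectral sparsification. \emph{STOC}, 2017.
\bibitem[LWZ25]{LWZ25} L.~C.~Lau, R.~Wang and H.~Zhou. Spectral sparsification by deterministic discrepancy walk. \emph{SOSA}, 2025.
\bibitem[MRSV17]{MRSV17} J.~Murtagh, O.~Reingold, A.~Sidford and S.~Vadhan. Derandomization beyond connectivity: undirected Laplacian systems in nearly logarithmic space. \emph{FOCS}, 2017.
\bibitem[NN93]{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
\bibitem[Rei08]{Rei08} O.~Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 2008.
\bibitem[RR20]{RR20} V.~Reis and T.~Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. \emph{SODA}, 2020.
\bibitem[SpT11]{SpT11} D.~Spielman and S.-H.~Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.}, 2011.
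\bibitem[SRS18]{SRS18} A.~Schild, S.~Rao and N.~Srivastava. Localization of electrical flows. \emph{SODA}, 2018.
\bibitem[SS11]{SS11} D.~Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.
\bibitem[ST17]{ST17} R.~Servedio and L.-Y.~Tan. Deterministic search for CNF satisfying assignments in almost polynomial time. \emph{FOCS}, 2017.
\bibitem[Tro12]{Tro12} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 2012.
\bibitem[WLZ26]{WLZ26} R.~Wang, L.~C.~Lau and H.~Zhou. Derandomizing matrix concentration inequalities from free probability. Preprint, 2026.
\end{thebibliography}

\end{document}
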